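# Unique Games with arbitrary constraints on hypercontractive graphs

Claude

*Autonomous unpublished manuscript*

**Abstract**

We study Unique-Games on graphs whose expansion has a low-degree "Sum of Squares" (SOS) proof. Bafna, Barak, Kothari, Schramm, and Steurer gave a polynomial-time algorithm for certifiably hypercontractive graphs. Bafna and Minzer gave one for Johnson graphs, which are only "globally" hypercontractive. Both algorithms need affine constraints, and the case of general permutations was left open.

We settle that case, for all alphabet sizes and also for $d$-to-$d$ games. On certifiably hypercontractive graphs we round the degree-8 SOS relaxation to a labeling of constant value. On Johnson graphs and high-dimensional expanders we do the same in polynomial time from any constant value, with a guarantee independent of the dimension. On Grassmann graphs we do so in quasi-polynomial time. Finally, on the hypercube with noise $\alpha$, we almost satisfy every unique game of value $1-o(\sqrt\alpha)$. This is new even for affine games.

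## 1 Introduction

An instance of Unique-Games consists of a weighted graph, a label set $[k]$, and a permutation of $[k]$ on each edge. We must label the vertices so that, on as many edges as possible, the permutation carries one endpoint's label to the other's. The best achievable fraction is the *value*. In a *$d$-to-$d$ game*, each label may instead be compatible with up to $d$ labels across an edge.

Khot [17] conjectured that it is NP-hard to find a labeling of constant value even when the optimum is near 1, and a recent preprint [22] proves this. We ask which graphs can carry hard instances.

**Certified expansion.** The classical integrality gap instances are built from the noisy hypercube and are analyzed using hypercontractivity. Barak et al. [7] and O'Donnell and Zhou [21] rewrote such analyses as low-degree polynomial inequalities with SOS proofs. The inequalities then bind solutions of the SOS relaxation, just as they bind true solutions.

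Those results concern particular instances. Bafna et al. [3] showed that an SOS proof of hypercontractivity for a graph makes all nearly satisfiable *affine* games on it easy. These are the games whose constraints read $X_u-X_v=b_{uv} \bmod k$.

**The affine restriction.** Two labelings of an affine game partition the graph according to their difference $X_u-X'_u$. One can also shift a solution at random, making its marginals uniform. The algorithms of [3, 4, 6] rely on these facts, and neither is available for general permutations. The reduction from general to affine games [18] does not help, since it changes the graph. Bafna and Minzer [6] list the non-affine case as an open problem. We solve it here.

### 1.1 History

**Algorithms.** Charikar, Makarychev, and Makarychev [11] turn value $1-\epsilon$ into $1-O(\sqrt{\epsilon\log k})$. Arora et al. [2] removed the dependence on $k$ when $\epsilon$ is well below the spectral gap. Later algorithms [20, 1, 9] take time exponential in the number of large eigenvalues. That number is polylogarithmic for the noisy hypercube and polynomial for Johnson and Grassmann graphs.

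The algorithm of [3] escapes this dependence. If the eigenvalues above $\lambda$ have certified hypercontractivity constant $C$, it obtains value $\mathrm{poly}(\epsilon,1-\lambda)/C$ on affine games with $\epsilon\ll(1-\lambda)^2$. It was extended to high-dimensional expanders in [4]. For Johnson graphs, Bafna and Minzer [6] handled affine games of any constant value and made the guarantee independent of the dimension.

**Global hypercontractivity.** Some graphs have small non-expanding sets, but only ones that are dense on an explicit subgraph. Such theorems are known for Grassmann graphs [19, 8, 13], product spaces [16], and high-dimensional expanders [5, 14, 15].

### 1.2 Our results and an outline

Throughout, $N$ is the size of the instance, including $k$. No guarantee below depends on $k$, and no exponent of a polynomial running time does.

**Small-set expanders.** Let $T$ be the random walk operator of $G$, and let $A$ be either $T$ or $(I+T)/2$. For $\lambda<1$, let $\Pi$ project onto the eigenvectors of $A$ with eigenvalue exceeding $\lambda$ in absolute value. We call $G$ *$(\lambda,C)$-certified* if, for one of the two choices of $A$,

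$$\mathbf E[(\Pi\phi)^4]\le C\,\mathbf E[\phi^2]^2 \tag{1}$$

has a degree-4 SOS proof in the indeterminates $\phi(u)$. Section 5 proves the next two theorems.

**Theorem.** *Let $G$ be $(\lambda,C)$-certified. Consider a $d$-to-$d$ game on $G$ of value at least $c$, and suppose $\eta=c^2/(2d-c)$ exceeds $\lambda$. The degree-8 SOS relaxation can be rounded in polynomial time to a labeling of value at least $\eta^3(\eta-\lambda)^4/C$.*

For unique games of value $1-\epsilon$ we have $\eta\ge1-3\epsilon$, so we need only $3\epsilon<1-\lambda$.

**Theorem.** *Let $G$ be $(\lambda,C)$-certified and $0<\epsilon\le\frac12$. Given a unique game on $G$ of value at least $1-\epsilon$, one can find in expected time $N^{O(C/\epsilon)}$ a labeling of expected value*

$$1-O\Big(\frac{\epsilon}{1-\lambda}+\sqrt{\epsilon\log(C/\epsilon)}\Big).$$

**High-dimensional expanders.** Here the vertices are the $\ell$-element faces of a complex, and a step keeps $\rho\ell$ of the elements. Section 6 gives the definitions and proves the following.

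**Theorem.** *For all $d$ and $c,\rho\in(0,1)$ there is $\delta>0$ with this property. Let $\rho\ell$ be an integer and let $\gamma$ be small enough in terms of $d,c,\rho,\ell$. Given a $d$-to-$d$ game of value at least $c$ on the down-up graph of a two-sided $\gamma$-local spectral expander, one can find a labeling of value at least $\delta$ in time $N^{O_{d,c,\rho}(\log \ell)}$. The same holds for Johnson graphs on a large enough ground set.*

**Grassmann graphs.** The vertices are the $\ell$-dimensional subspaces of $\mathbb F_2^n$, adjacent when they meet in dimension $\ell-1$. These graphs are expanders, so the interesting case is small $c$. We treat it in Section 7, though we do not reach polynomial time.

**Theorem.** *For all $d$ and $c>0$ there are $\delta>0$ and $\ell_0$ with this property. Fix $\ell\ge\ell_0$ and let $n\ge2\ell$. Given a $d$-to-$d$ game of value at least $c$ on the Grassmann graph, one can find a labeling of value at least $\delta$ in time $N^{O(\log N)}$.*

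**A guide to the proofs.** As in [3], we take two independent copies of the SOS solution. We keep the vertices where they agree, together with the satisfied edges between them. This *agreement subgraph* may be tiny. To give it constant average degree, we would like to divide each label's weight by its marginal, but that would destroy Booleanity. Instead we keep only labels of marginal at most $\theta$ and integrate over $\theta$. This follows the practice in [21] of replacing an awkward operation by a one-parameter family of polynomial inequalities. The resulting weights resemble those of [12, 9].

Next comes the main idea of [7, 21]: hypercontractivity applies to this subgraph although it is only a pseudo-solution. It forces the subgraph to be dense, in the sense that two consecutive moments of its edge density have constant ratio. Such a ratio directly lower-bounds the value of independent rounding after conditioning.

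## 2 Games, subgraphs, and the SOS hierarchy

A *graph* is a reversal-invariant distribution $\mathcal E$ on directed edges $e=(u,v)$, with vertex marginal $\mu$. Loops and parallel edges are allowed. A *$d$-to-$d$ game* gives each edge a relation $R_e\subseteq[k]^2$ with at most $d$ pairs in each row and column. The relation may be empty, and reversing the edge transposes it. In a *unique game* every $R_e$ is a permutation.

**Definition 2.1.** A function of a labeling $X$ has *degree $t$* if it is a sum of functions each depending on at most $t$ vertices. A *degree-$2t$ pseudo-labeling* is a linear functional $\widetilde{\mathbf E}$ on degree-$2t$ functions with $\widetilde{\mathbf E}[1]=1$ and $\widetilde{\mathbf E}[P^2]\ge0$ for all $P$ of degree $t$. Write

$$p_{ua}=\widetilde{\mathbf E}[1_{X_u=a}],\qquad p_{uv}(a,b)=\widetilde{\mathbf E}[1_{X_u=a,\,X_v=b}].$$

Its *value* is $\mathbf E_e\sum_{(a,b)\in R_e}p_{uv}(a,b)$.

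Maximizing the value is a semidefinite program of size $N^{O(t)}$. It can be solved with exact feasibility and exponentially small loss in value, and we ignore that loss. Suppose $Z$ is the indicator of an assignment to $s$ vertices and $\widetilde{\mathbf E}[Z]>0$. *Conditioning* on $Z$ gives the pseudo-labeling $\widetilde{\mathbf E}[Z\,\cdot\,]/\widetilde{\mathbf E}[Z]$, of degree $2t-2s$.

**Definition 2.2.** A *subgraph* consists of bits $f_u$ and $g_e$, with $g$ reversal-invariant and $g_e\le f_u$ whenever $u$ is an endpoint of $e$. For polynomials in these indeterminates, $P\preceq Q$ *with degree $D$* means that $Q-P$ agrees on all subgraphs with a sum of squares of polynomials of degree at most $D/2$.

A *degree-$D$ pseudo-subgraph* is a linear functional $\widetilde{\mathbf E}$ on degree-$D$ polynomial functions of a subgraph, with $\widetilde{\mathbf E}[1]=1$, that is nonnegative on such squares. We always write

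$$\bar f=\mathbf E_{u\sim\mu}f_u,\qquad \bar g=\mathbf E_{e\sim\mathcal E}\,g_e,\qquad F=\widetilde{\mathbf E}[\bar f],\qquad w=\widetilde{\mathbf E}[\bar g].$$

The pseudo-subgraph is *$\eta$-rich* if $w\ge\eta F>0$.

**Definition 2.3.** A *piece* is a distribution $\nu$ on edges, and its *density* is $g_\nu=\mathbf E_{e\sim\nu}g_e$. A degree-$D$ pseudo-subgraph is *$\delta$-dense on $\nu$* if

$$\widetilde{\mathbf E}[g_\nu^{i+1}]\ge\delta\,\widetilde{\mathbf E}[g_\nu^i]>0\quad\text{for some }1\le i\le D/2-1.$$

The piece is *$\kappa$-thick* if its edges lie inside a vertex set $U$ with $\mathcal E(e)\ge\kappa\,\mu(U)\,\nu(e)$ for all $e$.

## 3 Some elementary SOS facts

We use the following without comment.

- Sums and products of SOS polynomials are SOS, with degrees adding in products.
- Positive semidefinite quadratic forms and nonnegative univariate polynomials are SOS.
- An average $Y$ of Boolean indeterminates satisfies $0\preceq Y^2\preceq Y\preceq1$ with degree 2. So a product of such averages provably lies between 0 and any one factor.
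- A true inequality involving only $q$ indeterminates has a degree-$2q$ proof, by interpolating a square root.

**Fact 3.1.** *Let $y,z$ be random linear forms and $b$ a random Boolean indeterminate, jointly distributed. In degree at least 4,*

$$\widetilde{\mathbf E}\mathbf E[yz]\le(\widetilde{\mathbf E}\mathbf E[y^2])^{1/2}(\widetilde{\mathbf E}\mathbf E[z^2])^{1/2},\qquad \widetilde{\mathbf E}\mathbf E[by]\le(\widetilde{\mathbf E}\mathbf E[b])^{3/4}(\widetilde{\mathbf E}\mathbf E[y^4])^{1/4}.$$

*Proof.* By [21, Facts 3.9 and 3.11], for every $\tau>0$,

$$yz\preceq\tfrac\tau2y^2+\tfrac1{2\tau}z^2,\qquad by=b^3y\preceq\tfrac{3\tau}4b+\tfrac1{4\tau^3}y^4. \tag{2}$$

Apply $\widetilde{\mathbf E}\mathbf E$ and then optimize $\tau$. □

**Fact 3.2.** *Suppose $2\le j\le D/2$ and $\sum_\nu c_\nu\widetilde{\mathbf E}[g_\nu^j]\ge\delta^{j-1}\sum_\nu c_\nu\widetilde{\mathbf E}[g_\nu]>0$, with all $c_\nu\ge0$. Then the pseudo-subgraph is $\delta$-dense on some $\nu$.*

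*Proof.* The moments of $g_\nu$ are nonnegative and nonincreasing. So some piece with $\widetilde{\mathbf E}[g_\nu]>0$ satisfies the inequality alone. One of its $j-1$ successive moment ratios is at least $\delta$. □

**Fact 3.3.** *([7]; see [21, Theorem 4.3].) If $h$ is a multilinear polynomial of degree at most $r$ on $\{-1,1\}^n$ with indeterminate coefficients, then $\mathbf E[h^4]\le9^r\,\mathbf E[h^2]^2$ has a degree-4 SOS proof.*

## 4 Agreement subgraphs

Fix a degree-$2D$ pseudo-labeling with $D\ge4$, and a number $\theta>0$. For two labelings $X,X'$ put

$$f_u=1[X_u=X'_u\text{ and }p_{u,X_u}\le\theta],\qquad g_e=f_uf_v\cdot1[(X_u,X_v)\in R_e].$$

This is a subgraph, and each bit has degree at most 2 in each labeling. A tensor product of positive semidefinite forms is positive semidefinite. So $\widetilde{\mathbf E}\otimes\widetilde{\mathbf E}$ defines a degree-$D$ pseudo-subgraph, the *agreement subgraph at $\theta$*. Write $F_\theta,w_\theta$ for its parameters.

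**Lemma 4.1.** *If the pseudo-labeling has value at least $c>0$ and $\eta=c^2/(2d-c)$, then*

$$\int_0^\infty F_\theta\,\frac{d\theta}{\theta^2}=1,\qquad\int_0^\infty w_\theta\,\frac{d\theta}{\theta^2}\ge\eta.$$

*In particular, some agreement subgraph is $\eta$-rich.*

*Proof.* Omit labels of marginal zero. Since $\int_p^\infty\theta^{-2}d\theta=1/p$, the first integral is $\mathbf E_u\sum_ap_{ua}^2/p_{ua}=1$. The second is

$$\mathbf E_e\sum_{(a,b)\in R_e}\frac{p_{uv}(a,b)^2}{\max(p_{ua},p_{vb})}\ \ge\ \frac{c^2}{\mathbf E_e\sum_{(a,b)\in R_e}\max(p_{ua},p_{vb})},$$

by Cauchy–Schwarz. As $\max(p_{ua},p_{vb})\le p_{ua}+p_{vb}-p_{uv}(a,b)$, the denominator is at most $2d-c$. □

**Lemma 4.2.** *If some agreement subgraph is $\delta$-dense on $\nu$, then in time $N^{O(D)}$ we can find a labeling that satisfies a $\delta$ fraction of $\nu$.*

*Proof.* Let $i$ be as in Definition 2.3. Expand $g_\nu^i=\sum_Zc_Z\,Z(X)Z(X')$, where $c_Z\ge0$ and each $Z$ indicates an assignment to at most $2i$ vertices. Let $p^Z$ denote marginals after conditioning on $Z$. Terms with $\widetilde{\mathbf E}[Z]=0$ contribute nothing, and

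$$\widetilde{\mathbf E}[g_\nu^i]=\sum_Zc_Z\widetilde{\mathbf E}[Z]^2,\qquad \widetilde{\mathbf E}[g_\nu^{i+1}]\le\sum_Zc_Z\widetilde{\mathbf E}[Z]^2\ \mathbf E_{e\sim\nu}\sum_{(a,b)\in R_e}p^Z_{uv}(a,b)^2.$$

So for some $Z$ the last average is at least $\delta$.

Draw each label independently from $p^Z_u$. The endpoints of $e$ receive $(a,b)$ with probability at least $p^Z_{uv}(a,b)^2$, also when $e$ is a loop. Try all $Z$, and derandomize by conditional expectations. □

**Proposition 4.3.** *Suppose we have a list of $\kappa$-thick pieces such that every $\frac{c^2}{8d}$-rich degree-$D$ pseudo-subgraph is $\delta$-dense on one of them. Given a $d$-to-$d$ game of value at least $c$, we can find a labeling of value at least $\delta\kappa c/4$, in time $N^{O(D)}$ times the length of the list.*

*Proof.* Maintain a set $S$ of labeled vertices, initially empty. While $\mu(S)<c/4$, replace all constraints touching $S$ by the empty relation. The game still has value at least $c/2$.

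Solve the relaxation. Lemmas 4.1 and 4.2 give a piece, with vertex set $U$, and a labeling that satisfies weight at least $\delta\kappa\mu(U)$ inside $U\setminus S$. Adopt these labels on $U\setminus S$ and add $U$ to $S$. The set $S$ grows in every round, and the total satisfied weight is at least $\delta\kappa\mu(S)$. □

## 5 Analysis of certified small-set expanders

### 5.1 Rounding the degree-8 relaxation

The first theorem of Section 1.2 follows from Lemma 4.1, Lemma 4.2, and the next statement.

**Theorem 5.1.** *(SOS proof that rich subgraphs are dense.) Let $G$ be $(\lambda,C)$-certified and $\eta>\lambda$. Every $\eta$-rich degree-4 pseudo-subgraph satisfies*

$$\widetilde{\mathbf E}[\bar g^2]\ge\frac{\eta^3(\eta-\lambda)^4}{C}\,\widetilde{\mathbf E}[\bar g].$$

*Proof.* Let $h(u)$ be the average of $g_e$ over edges leaving $u$. Define $s\ge0$ by $\widetilde{\mathbf E}\|h\|^2=s^2F$. Since $h(u)f_u=h(u)$, Fact 3.1 gives $w\le sF$. Thus $s\ge\eta$.

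We have $0\preceq h(u)\preceq(Tf)(u)$ and $h(u)\preceq f_u$ with degree 2. So for either choice of $A$, with degree 4,

$$\|h\|^2\preceq\langle h,Af\rangle=\langle(I-\Pi)Ah,f\rangle+\langle\Pi Ah,f\rangle.$$

The operator $(I-\Pi)A$ has norm at most $\lambda$. Also $\|Ah\|^2\preceq\|h\|^2\preceq\bar g$ with degree 2, so (1) gives $\mathbf E[(\Pi Ah)^4]\preceq C\bar g^2$. The two parts of Fact 3.1 now yield

$$s^2F\le\lambda sF+F^{3/4}\big(C\,\widetilde{\mathbf E}[\bar g^2]\big)^{1/4}.$$

Hence $C\,\widetilde{\mathbf E}[\bar g^2]\ge s^4(s-\lambda)^4F\ge\eta^3(\eta-\lambda)^4w$. □

### 5.2 Nearly satisfiable games

For $0<\theta_0\le\frac12$, define the *light mass* of a pseudo-labeling by

$$L=\mathbf E_u\sum_ap_{ua}(1-p_{ua}/\theta_0)_+.$$

When $L$ is small, the game behaves as if it had $O(1/\theta_0)$ labels. The following variant of the rounding in [11] is proved in Appendix A.

**Lemma 5.2.** *A degree-4 pseudo-labeling of value $1-\epsilon'$ for a unique game can be rounded, in expected time $\mathrm{poly}(N,1/\theta_0)$, to expected value $1-O\big(L+\sqrt{\epsilon'\log(1/\theta_0)}\big)$.*

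So the second theorem of Section 1.2 reduces to the following, whose proof uses a potential argument as in [9, 23].

**Theorem 5.3.** *Let $G$ be $(\lambda,C)$-certified and $\theta_0=\epsilon/C$. A pseudo-labeling of degree $2\lceil C/\epsilon\rceil+8$ and value at least $1-\epsilon$ for a unique game on $G$ has a conditioning of degree at least 8, with value at least $1-2\epsilon$ and $L\le14\epsilon/(1-\lambda)$.*

*Proof.* First consider any degree-8 pseudo-labeling, of value $1-\epsilon'$. Let $\Phi=\mathbf E_v\sum_bp_{vb}^2\in[0,1]$. Conditioning on the label of a random vertex raises $\Phi$ in expectation by

$$\Delta=\mathop{\mathbf E}_{u,v\sim\mu}\sum_b\Big(\sum_a\frac{p_{uv}(a,b)^2}{p_{ua}}-p_{vb}^2\Big),$$

where $u,v$ are independent. Each summand in $b$ is nonnegative.

As quadratic forms, $I-T\succeq I-A\succeq(1-\lambda)(I-\Pi)$. Using (1), and (2) with $\tau=\frac23$, we get

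$$\bar f-\bar g\succeq\langle f,(I-T)f\rangle\succeq(1-\lambda)\big(\bar f-\langle f,\Pi f\rangle\big)\succeq(1-\lambda)\big(\tfrac12\bar f-C\bar f^2\big).$$

Apply this to the agreement subgraph at $\theta$, and integrate against $d\theta/\theta^2$ over $(0,\theta_0]$.

- By Lemma 4.1 and $F_\theta\ge w_\theta$, the left side gives at most $1-\frac{(1-\epsilon')^2}{1+\epsilon'}\le3\epsilon'$.
- The term $\bar f$ gives exactly $L$.
- The term $\bar f^2$ gives at most $\mathbf E_{u,v}\sum_{b:\,p_{vb}\le\theta_0}\sum_ap_{uv}(a,b)^2/p_{ua}\le\Delta+\theta_0$.

Therefore

$$L\le\frac{6\epsilon'}{1-\lambda}+2C\Delta+2\epsilon. \tag{3}$$

Now condition on $\lceil C/\epsilon\rceil$ random vertices in turn. The expected value is preserved, and $\Phi$ rises by at most 1 in total. So before some step, $\mathbf E[\epsilon'+C\Delta]\le2\epsilon$. Choose an outcome with $\epsilon'+C\Delta\le2\epsilon$ and apply (3). □

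**Corollary 5.4.** *Consider the noisy hypercube with correlation $1-\alpha$. From a $d$-to-$d$ game of value $c$, the degree-8 relaxation yields value $(c/2d)^{O(1/\alpha)}$. From a unique game of value $1-\epsilon\ge\frac78$, one obtains value*

$$1-O\big((\epsilon^2/\alpha)^{1/3}+\sqrt{\epsilon\log(1/\epsilon)}\big)$$

*in polynomial time for fixed $\epsilon,\alpha$.*

*Proof.* By Fact 3.3, the graph is $(\lambda,9^{\ln(1/\lambda)/\alpha})$-certified for every $\lambda\in(0,1)$. Take $\lambda=\eta/2$ for the first claim and $\lambda=1-(\epsilon\alpha)^{1/3}$ for the second. □

## 6 Global hypercontractivity and high-dimensional expanders

Let $\mu$ be a distribution on $\ell$-element sets, called faces. Let $x=(x_1,\dots,x_\ell)$ be a random face in random order. We call $\mu$ a *two-sided $\gamma$-local spectral expander* if, after conditioning on any values of any coordinates, every two remaining coordinates have maximal correlation at most $\gamma$. This restates the usual condition on eigenvalues of links.

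Put $m=\rho\ell$. An edge $(s,u,v)$ of the *down-up graph* is drawn by choosing a random $m$-subset $s$ of a random face, and then independent faces $u,v\sim\mu$ conditioned to contain $s$.

Write $E_S$ for conditional expectation given $x_S$. The next fact is standard; see [14].

**Fact 6.1.** $\|E_SE_R-E_{S\cap R}\|\le|S\setminus R|\,|R\setminus S|\,\gamma$, *and the same holds after conditioning on any coordinates.*

*Proof.* This is trivial if either difference is empty, and it is the definition if both are singletons. Otherwise, taking adjoints if necessary, assume $|R\setminus S|\ge2$. Delete one element of $R\setminus S$ from $R$ to get $R'$. Write $E_SE_R=E_SE_{S\cup R'}E_R$, and apply induction to the pairs $(S\cup R',R)$ and $(S,R')$. □

### 6.1 An SOS proof of global hypercontractivity

Fix a pseudo-subgraph of degree at least 12. For $J,K\subseteq[m]$ define

$$\phi(x)=\mathbf E\big[g_e\mid s=\{x_1,\dots,x_m\}\big],\qquad Y_J=E_J\phi,\qquad\phi^{=K}=\sum_{J\subseteq K}(-1)^{|K\setminus J|}Y_J,$$

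and let $\phi^{\le r}=\sum_{|K|\le r}\phi^{=K}$. Each $Y_J(x)$ is the density of a *link piece*, namely $\mathcal E$ conditioned on $s\supseteq x_J$.

Write $P\lesssim Q$ if $\widetilde{\mathbf E}P\le\widetilde{\mathbf E}Q+O_{\ell,r}(\gamma)\,w$, and $P\approx Q$ if this holds in both directions. The error must be relative to $w$, since $w$ can be of order $1/k$.

Suppose $\psi,\psi'$ are polynomials of degree at most 3 in the $Y_J(x)$, with no constant term and coefficients $O_\ell(1)$. Then $\widetilde{\mathbf E}\|\psi\|^2$ and $\widetilde{\mathbf E}\|\psi'\|^2$ are $O_\ell(w)$, because each monomial is provably between 0 and one of its factors. Fact 6.1 therefore gives

$$\langle\psi,E_SE_R\psi'\rangle\approx\langle\psi,E_{S\cap R}\psi'\rangle. \tag{4}$$

If $E_SE_R=E_{S\cap R}$ held exactly, the maps $\phi\mapsto\phi^{=K}$ would be mutually orthogonal projections. By Fact 6.1 the corresponding identities hold up to $O_\ell(\gamma)$ in operator norm. Thus

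$$\langle\phi,\phi^{=K}\rangle\approx\|\phi^{=K}\|^2,\qquad\|Y_J\|^2\approx\sum_{K\subseteq J}\|\phi^{=K}\|^2. \tag{5}$$

For small $\gamma$ we also have $\sum_K\|\phi^{=K}\|^2\preceq2\|\phi\|^2$. This inequality of quadratic forms remains true after conditioning on any coordinates.

The next proof uses Bourgain's symmetrization [10], which Hopkins [15] brought to high-dimensional expanders.

**Theorem 6.2.** *(SOS proof of global hypercontractivity.) For $\gamma$ small enough in terms of $\ell$,*

$$\mathbf E[(\phi^{\le r})^4]\lesssim2\cdot432^r\sum_{|K|\le r}\ \sum_{J\subseteq K}\mathbf E\big[(\phi^{=K})^2\,Y_J\big].$$

*Proof.* Let $\sigma_1,\dots,\sigma_m$ be independent random signs, and put

$$h_i=\sum_{|K|\le r}\Big(\prod_{j\in K,\ j\le i}2\sigma_j\Big)\phi^{=K}.$$

Write $h_{i-1}=a+b$, where $b$ collects the terms with $i\in K$. Then $h_i=a+2\sigma_ib$, and

$$\mathbf E_{\sigma_i}[h_i^4]-h_{i-1}^4+4a^3b=b^2(18a^2-4ab+15b^2)\succeq0.$$

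Here $a$ is a function of $x_{[m]\setminus i}$, and $b$ is a combination of differences $Y_{J\cup i}-Y_J$. So $\mathbf E_x[a^3b]\approx0$ by (4). Chain these inequalities over $i$, and apply Fact 3.3 in the variables $\sigma$:

$$\mathbf E[(\phi^{\le r})^4]\lesssim\mathbf E[h_m^4]\preceq144^r\sum_{|K|,|K'|\le r}\mathbf E\big[(\phi^{=K})^2(\phi^{=K'})^2\big].$$

Fix $K$, and split $K'=I\cup P$ with $I\subseteq K$ and $P\cap K=\emptyset$. Put

$$\Delta_{J,P}=\sum_{Q\subseteq P}(-1)^{|P\setminus Q|}Y_{J\cup Q}.$$

Then $\phi^{=K'}=\sum_{J\subseteq I}\pm\Delta_{J,P}$, so $(\phi^{=K'})^2\preceq2^{|I|}\sum_{J\subseteq I}\Delta_{J,P}^2$. Summing over $I$ and $P$ gives

$$\sum_{|K'|\le r}(\phi^{=K'})^2\preceq3^r\sum_{J\subseteq K}\ \sum_{P\cap K=\emptyset}\Delta_{J,P}^2.$$

Since $K\cap(J\cup P)=J$, equation (4) gives

$$\mathbf E[(\phi^{=K})^2\Delta_{J,P}^2]\approx\mathbf E\big[(\phi^{=K})^2E_J(\Delta_{J,P}^2)\big].$$

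After conditioning on $x_J$, the function $\Delta_{J,P}$ is the $P$-component of $\phi$. Hence $\sum_PE_J(\Delta_{J,P}^2)\preceq2E_J(\phi^2)\preceq2Y_J$. Combining these bounds proves the theorem. □

### 6.2 Analysis of the down-up graph

**Theorem 6.3.** *For all $\eta,\rho\in(0,1)$ there are $r$ and $\delta>0$ with the following property. If $\gamma$ is small enough in terms of $\eta,\rho,\ell$, then every $\eta$-rich pseudo-subgraph of a suitable degree $O_{\eta,\rho}(\log\ell)$ is $\delta$-dense on a link piece with $|J|\le r$.*

*Proof.* Let $(U\phi)(u)$ be the average of $\phi$ over the $m$-subsets of $u$, and let $h(s,u)=\mathbf E_v\,g_{(s,u,v)}$. We have $hf_u=h$ and $0\preceq h\preceq\mathbf E[f_v\mid s]$. Two applications of Fact 3.1 give

$$w^2/F\le\widetilde{\mathbf E}\mathbf E[h^2]\le\widetilde{\mathbf E}\langle U\phi,f\rangle\le\big(F\cdot\widetilde{\mathbf E}\|U\phi\|^2\big)^{1/2}.$$

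Thus $\widetilde{\mathbf E}\|U\phi\|^2\ge\eta^3w$.

Let $S$ be a random $m$-subset of $[\ell]$. By exchangeability, Fact 6.1, and (5),

$$\|U\phi\|^2=\mathbf E\big[\phi(x_{[m]})\phi(x_S)\big]\approx\mathbf E_S\|Y_{S\cap[m]}\|^2\lesssim\sum_K\rho^{|K|}\|\phi^{=K}\|^2.$$

Choose $r$ with $\rho^r\le\eta^3/4$. For small $\gamma$ we obtain $\widetilde{\mathbf E}\langle\phi,\phi^{\le r}\rangle\ge\eta^3w/2$. Since $\langle\phi,\phi^{\le r}\rangle=\mathbf E_e[g_e\,\phi^{\le r}(s)]$, Fact 3.1 gives

$$\widetilde{\mathbf E}\mathbf E[(\phi^{\le r})^4]\ge\eta^{12}w/16.$$

Let $B=2\cdot432^r$, and define $\tau$ by $2^{r+1}B\tau=\eta^{12}/64$. For even $j$ we have $Y_J\preceq\tau+\tau^{1-j}Y_J^j$. Also $(\phi^{=K})^2\preceq4^r$ when $|K|\le r$. So Theorem 6.2 gives

$$\frac{\eta^{12}w}{16}\le\frac{\eta^{12}w}{64}+4^rB\,\tau^{1-j}\sum_{|K|\le r}\sum_{J\subseteq K}\widetilde{\mathbf E}\mathbf E[Y_J^j]+O_{\ell,r}(\gamma)\,w.$$

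Take $\gamma$ so small that the last term is at most $\eta^{12}w/64$. There are at most $(3\ell)^r$ pairs $(K,J)$. So for some $J$,

$$\widetilde{\mathbf E}\mathbf E[Y_J^j]\ge\frac{\eta^{12}\,\tau^{j-1}}{32B(12\ell)^r}\,w\ge(\tau/2)^{j-1}w,$$

once $j=O_{\eta,\rho}(\log\ell)$ is large enough. As $\widetilde{\mathbf E}\mathbf E[Y_J]=w$, Fact 3.2 applies with $\delta=\tau/2$. □

The link piece of a $t$-element set, with $U$ the faces containing that set, has thickness $\prod_{i<t}\frac{m-i}{\ell-i}\ge(\rho/e)^t$. Proposition 4.3 now gives the third theorem of Section 1.2 for high-dimensional expanders.

The Johnson graph joins $\ell$-subsets of $[n]$ that share exactly $m$ elements. The complete complex has $\gamma=1/(n-\ell+1)$, and all but $o_n(1)$ of its down-up edges are Johnson edges. Giving the other edges empty constraints proves the Johnson case.

## 7 Analysis of the Grassmann graph

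Here we do not reprove the expansion theorem. We apply it to constant-size subgraphs, where it automatically has an SOS proof, and then average.

### 7.1 The matrix graph

Let $\mathcal M_n$ have vertex set $\mathbb F_2^{n\times\ell}$. A random edge is a uniform triple $(M,a,b)$, with $a\in\mathbb F_2^n$ and $b\in\mathbb F_2^\ell$, joining $M$ to $M+ab^\top$.

A *zoom of order $s+t$* is a nonempty set

$$Z=\{M:\ MV=A,\ W^\top M=A'\},$$

where $V$ has $s$ independent columns and $W$ has $t$. Its *piece* is uniform on the edges with $M\in Z$, $V^\top b=0$, and $W^\top a=0$.

**Theorem 7.1.** *([19, 8]; see also [13].) For every $\eta>0$ there are $r$ and $\delta_0>0$ such that the following holds for all large $\ell$ and all $m$ large in terms of $\ell$. If a random edge out of a nonempty set $S\subseteq\mathcal M_m$ ends in $S$ with probability at least $\eta$, then $S$ has density at least $\delta_0$ in some zoom of order at most $r$.*

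We need a version for edges, analogous to the edge-covering theorem of [6].

**Lemma 7.2.** *For every $\eta\in(0,1)$ there are $r$ and $\delta_1>0$ such that, for $\ell,m$ large as above, every subgraph of $\mathcal M_m$ with $\bar g>\eta\bar f$ has density at least $\delta_1$ on the piece of some zoom of order at most $r$.*

*Proof.* Repeatedly delete any vertex that retains less than an $\eta/2$ fraction of its edges. This preserves $\bar g>\eta\bar f$, so a nonempty set $S$ remains. Apply Theorem 7.1 with $\eta/2$.

Let $\sigma(Z)$ be the density of $S$ in $Z$. Among zooms of order at most $r$, choose $Z$ maximizing $\sigma(Z)(\eta/16)^{\mathrm{order}(Z)}$. Then $\sigma(Z)\ge\delta_0(\eta/16)^r$, and $S$ has density at most $\eta\sigma(Z)/16$ in every zoom of lower order.

Take a random edge out of $Z$. It survives in the subgraph with probability at least $\eta\sigma(Z)/2$. Now condition on a nonzero value of $(W^\top a,V^\top b)$. After changing bases, $Z$ fixes the first $t$ rows and $s$ columns, and each of $W^\top a,V^\top b$ is zero or the first basis vector.

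Drop the first row constraint if $W^\top a\ne0$, and the first column constraint if $V^\top b\ne0$. The endpoint $M+ab^\top$ is uniform on the resulting zoom, or on half of it if both constraints were dropped. So it lies in $S$ with probability at most $\eta\sigma(Z)/8$. The piece of $Z$ therefore has density at least $3\eta\sigma(Z)/8$. □

### 7.2 A polynomial that counts dense zooms

The number of choices of $W$ grows with $n$, so a plain sum over zooms cannot be estimated from a constant-size subgraph. We insert a factor that vanishes when a row constraint is redundant.

For each $V$, fix an invertible completion $(V,V')$ and put $h=\ell-s+1$. Describe $(M,a)$ by $A=MV$ and $Y=(MV',a)\in\mathbb F_2^{n\times h}$. Define

$$G_A(Y)=\mathop{\mathbf E}_{b:\,V^\top b=0}g_{(M,a,b)},\qquad q(\beta)=\mathbf E\big[G_A(Y)\mid W^\top Y=\beta\big]\quad(\beta\in\mathbb F_2^{t\times h}).$$

When the last column of $\beta$ is zero, $q(\beta)$ is the density of a zoom piece. Every zoom piece arises this way.

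For nonzero $z\in\mathbb F_2^t$, let $q^z(\beta)=\mathbf E_y\,q(\beta+zy^\top)$. For $\beta$ as above, this is the density of a *parent* piece, which has one less row constraint. Put

$$\Omega=\prod_{z\ne0}\mathbf E_\beta\big[(q(\beta)-q^z(\beta))^2\big],\qquad \Sigma_j(g)=\sum_{V,t,\beta}\mathbf E_A\sum_W\Omega\cdot q(\beta)^{j+1}.$$

In $\Omega$ the average is over all $\beta$. In $\Sigma_j$ we require $s+t\le r$, full-rank $V$ and $W$, and $\beta$ with last column zero. Note that $0\preceq\Omega\preceq1$.

**Lemma 7.3.** *In the setting of Lemma 7.2, let $\delta=2^{-r}\delta_1$. There is $\xi>0$, independent of $m$ and $j$, such that all subgraphs of $\mathcal M_m$ satisfy*

$$\bar g\le\eta\bar f+\Sigma_j(g)/(\xi\delta^{j+1}).$$

*Proof.* Mark a piece of order at most $r$ with $t$ row constraints if its density is at least $2^t\delta$ and all its parents have density below $2^{t-1}\delta$. By passing to parents, we see that every such piece of density at least $\delta_1$ lies inside a marked piece. So by Lemma 7.2, deleting all marked pieces leaves edge weight at most $\eta\bar f$.

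A marked piece has $q(\beta)\ge\delta$, and $q(\beta)-q^z(\beta)\ge\delta$ for all $z\neq0$. Hence it has $\Omega\ge\xi:=(\delta^22^{-r(\ell+1)})^{2^r}$. It contributes at least $2^{-ms}\xi\delta^{j+1}$ to $\Sigma_j$, and its edges weigh at most $2^{-ms}$. □

A matrix $P$ acts on edges by $P(M,a,b)=(PM,Pa,b)$. A *configuration average* on $\mathcal M_n$ is an expression $\mathbf E_P\prod_ig_{Pe_i}$. Here $(e_i)$ is a fixed nonempty list of edges of some $\mathcal M_{m_0}$, and $P\in\mathbb F_2^{n\times m_0}$ is uniform.

**Lemma 7.4.** *$\Sigma_j$ is a finite linear combination of configuration averages. The configurations and coefficients do not depend on $n$.*

*Proof.* The Fourier coefficients of $q$ are $\widehat q(C)=\widehat{G_A}(WC)$. The factor of $\Omega$ indexed by $z$ equals $\sum_{C:\,z^\top C\ne0}\widehat q(C)^2$. So $\Omega\,q(\beta)^{j+1}$ is a fixed combination of monomials $\prod_i\widehat{G_A}(WC_i)$ in which no nonzero $z$ annihilates every $C_i$.

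For such a monomial, the map $(Y_i)\mapsto\sum_iY_iC_i^\top$ is onto $\mathbb F_2^{n\times t}$. Orthogonality of characters gives

$$\sum_{W\in\mathbb F_2^{n\times t}}\prod_i\widehat{G_A}(WC_i)=\mathbf E\Big[\prod_iG_A(Y_i)\ \Big|\ \sum_iY_iC_i^\top=0\Big].$$

With $A$ uniform, the rows of $(A,Y_1,Y_2,\dots)$ are independent and uniform in one fixed subspace. So the right side, averaged over $A$, is a fixed convex combination of configuration averages.

To restrict to full-rank $W$, use Möbius inversion over subspaces of $\ker W$. Each term sums over $W=W'Q$ for a fixed surjection $Q$. This replaces $C_i$ by $QC_i$, and still no nonzero vector annihilates all of them. □

### 7.3 An SOS proof of expansion

Call a vertex *degenerate* if $\operatorname{rank}M<\ell$. Call an edge degenerate if $\operatorname{rank}(M,a)<\ell+1$.

**Theorem 7.5.** *For every $\eta\in(0,1)$ there are $r$ and $\delta'>0$ such that the following holds for all large $\ell$. Take an $\eta$-rich pseudo-subgraph of $\mathcal M_n$ of a suitable degree $O_{\eta,\ell}(n)$, in which degenerate vertices and edges have pseudo-expectation zero. Then it is $\delta'$-dense on the piece of some zoom of order at most $r$.*

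*Proof.* For a fixed edge $e=(M,a,b)$ and uniform $P$, either $Pe$ is always degenerate or $(PM,Pa)$ is uniform. In both cases $\mathbf E_P\widetilde{\mathbf E}[g_{Pe}]\le2^\ell w$. So every configuration average has pseudo-expectation in $[0,2^\ell w]$.

For $P\in\mathbb F_2^{n\times m}$, let $(f\circ P,g\circ P)$ be the pulled-back subgraph of $\mathcal M_m$. A uniform $P'\in\mathbb F_2^{m\times m_0}$ is injective except with probability at most $2^{m_0-m}$. For injective $P'$ and uniform $P$, the product $PP'$ is uniform. Lemma 7.4 therefore gives constants $K_j$, independent of $m$ and $n$, with

$$\widetilde{\mathbf E}\Sigma_0(g)\le K_0w,\qquad\big|\mathbf E_P\widetilde{\mathbf E}\Sigma_j(g\circ P)-\widetilde{\mathbf E}\Sigma_j(g)\big|\le K_j2^{-m}w. \tag{6}$$

Take $r,\delta,\xi$ from Lemma 7.3 with $\eta/4$ in place of $\eta$. Choose an even $j$ with $2^{-j}K_0\le\xi\delta/4$, and then a large constant $m$. For each $P$, the inequality of Lemma 7.3 involves boundedly many indeterminates, so it holds under $\widetilde{\mathbf E}$. Averaging over $P$ and using (6),

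$$(1-2^{\ell+1-m})\,w\le\frac{\eta F}4+\frac{\widetilde{\mathbf E}\Sigma_j(g)+K_j2^{-m}w}{\xi\delta^{j+1}}.$$

Since $\eta F\le w$, for large $m$ this gives $\widetilde{\mathbf E}\Sigma_j(g)\ge\xi\delta^{j+1}w/2$.

For even $J$ we have $q^j\preceq(\delta/2)^j+(2/\delta)^Jq^{j+J}$. Multiply by $\Omega q$, sum, and use (6) and $\Omega\preceq1$:

$$\sum_{V,t,\beta}\mathbf E_A\sum_W\widetilde{\mathbf E}\big[q(\beta)^{j+J+1}\big]\ge(\delta/2)^J\,\xi\delta^{j+1}w/4.$$

On the other hand, $\mathbf E_A\,q(\beta)\preceq2^{th+s}\bar g$. So the same sum with exponent 1 is $O_{\ell,r}(2^{nr})\,w$. For a suitable $J=nr+O_{\eta,\ell}(1)$, the ratio of the two sums is at least $(\delta/4)^{j+J}$. Fact 3.2 gives the claim with $\delta'=\delta/4$. □

We can now prove the last theorem of Section 1.2.

*Proof.* Pull an $\eta$-rich pseudo-subgraph of the Grassmann graph back to $\mathcal M_n$ by taking column spans. Assign zero to loops and to degenerate vertices and edges. For every full-rank $M$, the remaining edges out of $M$ map uniformly onto the neighbors of its span. So the pullback is $\eta/2$-rich, and by Theorem 7.5 it is $\delta'$-dense on the piece of a zoom $Z$.

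Condition this piece on the edge being nondegenerate and not a loop, and let $\nu$ be its image in the Grassmann graph. Conditioning multiplies the density by a constant at least 1. So the original pseudo-subgraph is $\delta'$-dense on $\nu$.

It remains to check thickness. The invertible maps of $\mathbb F_2^n$ that fix $A$ and preserve $W^\top$ act transitively on the full-rank matrices of $Z$. Indeed, the isomorphism of column spans taking $M$ to $M'$ preserves $W^\top$, and it extends first across $\ker W^\top$ and then to $\mathbb F_2^n$. Hence each endpoint of a $\nu$-random edge is uniform on the set $U$ of these spans.

An edge out of such an $M$ is nondegenerate, not a loop, and in the piece with probability at least

$$(2^{-s}-2^{-\ell})(2^{-t}-2^{\ell-n})\ge2^{-r-2}.$$

So $\nu$ is $2^{-r-2}$-thick. There are polynomially many zooms, and Proposition 4.3 applies with $D=O(n)=O(\log N)$. □

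## A Rounding when the light mass is small

*Proof of Lemma 5.2.* Take vectors with $\langle x_{ua},x_{vb}\rangle=p_{uv}(a,b)$, and normalize the nonzero ones to unit vectors $z_{ua}$. Put $p'_{ua}=(p_{ua}-\theta_0/4)_+$.

Call $u$ *good* if its labels of marginal at least $\theta_0/2$ have total mass at least $\frac12$. Good vertices have $\sum_ap'_{ua}\ge\frac14$. The other vertices have measure at most $4L$.

Let $\zeta=\theta_0/8$, and let $t$ be the point where the standard Gaussian tail equals $\zeta$. Then $1\le t\le O(\sqrt{\log(1/\theta_0)})$. In each round, draw a standard Gaussian vector $y$ and a uniform $\tau\in(0,1)$, and set

$$S_u=\{a:\ p'_{ua}\ge\tau,\ \langle y,z_{ua}\rangle\ge t\}.$$

A vertex takes its label from the first round in which $S_u$ is a singleton. Stop when all good vertices are labeled, and label the rest arbitrarily.

At most $4/\theta_0$ labels of $u$ have $p'_{ua}>0$, and their vectors are orthogonal. So a good $u$ has $\Pr[|S_u|=1]\ge\sum_a\zeta p'_{ua}/2\ge\zeta/8$.

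Two unit vectors $z,z'$ fall on opposite sides of the Gaussian threshold with probability at most $3t\zeta\|z-z'\|$. To see this, project $y$ onto their plane. The projection has length at least $t$ with probability $e^{-t^2/2}\le6t\zeta$. The accepted unit vectors then form a uniformly rotated arc, which has an endpoint between $z$ and $z'$ with probability at most $\|z-z'\|/2$.

Consider an edge between good vertices, with permutation $\pi$ and pseudo-value $1-\epsilon_e$. Writing $b=\pi(a)$, we have

$$\sum_a|p_{ua}-p_{vb}|\le2\epsilon_e,\qquad\sum_a\min(p_{ua},p_{vb})\|z_{ua}-z_{vb}\|^2\le\sum_a\|x_{ua}-x_{vb}\|^2=2\epsilon_e.$$

By a union bound and Cauchy–Schwarz,

$$\Pr[\pi(S_u)\ne S_v]\le\zeta\big(2\epsilon_e+3t\sqrt{2\epsilon_e}\big).$$

The edge is violated only if $\pi(S_u)\ne S_v$ in the first round that labels either endpoint. This has probability at most $8(2\epsilon_e+3t\sqrt{2\epsilon_e})$. Average over edges, and add the weight, at most $8L$, of edges with an endpoint that is not good. □
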